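\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{pro}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{question}{Question}
\newtheorem{defn}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BA}{\mathbf{BA}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Av}{Av}

\begin{document}
\title{Badly Approximable Directions, Translation Surfaces and Fractals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\BA(S)$ be the set of badly approximable directions on a translation surface $S$. We prove that if $\tau$ is an absolutely friendly measure on $\R$, then $\tau(\BA(S))=0$ for all but countably many surfaces $S$ of area one. If $\mu$ is a non-atomic self-similar measure, of any dimension, there are no exceptions:
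\begin{center}
$\mu(\BA(S))=0$ for every translation surface $S$.
\end{center}
The second result extends to $C^1$ families of surfaces, and so to interval exchanges whose length data lie on a self-similar fractal. It carries theorems of Einsiedler--Fishman--Shapira and Simmons--Weiss from the torus to every genus. The proof uses no classification of invariant or stationary measures.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

L. Fishman showed in \cite{F} that the badly approximable matrices form a winning set on the support of any absolutely friendly measure $\tau$. He ended by asking whether they are $\tau$-null, and gave an example on the line for which they are not. This left the problem of deciding when nullity holds.

Einsiedler, Fishman and Shapira \cite{EFS} proved nullity for the middle third Cantor set. Simmons and Weiss \cite{SW} proved it for self-similar measures, and B\'enard, He and Zhang \cite{BHZ} obtained a full Khintchine theorem. All three proofs take place in the space of lattices. The first two rest on the measure classification theorems of Lindenstrauss \cite{L} and of Benoist and Quint \cite{BQ}.

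Badly approximable numbers are the genus one case of badly approximable directions on a translation surface, such as the unfolding of a rational billiard table. The winning half of the theory is known in higher genus. After Kleinbock and Weiss \cite{KW} established full dimension, Chaika, Cheung and Masur \cite{CCM} proved that these directions form an absolute winning set. They therefore have full dimension in the Cantor set \cite{BFKRW}. They are Lebesgue null on every surface (see \cite{CE}), and Veech \cite{V} proved that Cantor almost every direction is uniquely ergodic.

As far as we know, nullity for the Cantor measure on an arbitrary surface was open. The tools used for lattices are missing here. Ratner's theorems fail for strata of translation surfaces \cite{CSW}, and the theorem of Eskin and Mirzakhani \cite{EM} assumes invariance under the horocycle flow, which a fractal measure does not provide.

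Theorem \ref{main} below says that for every absolutely friendly measure on the line, nullity fails on at most countably many surfaces. Theorem \ref{fractal} and Corollary \ref{directions} say that for a self-similar measure it never fails. Both come from a finiteness statement, Theorem \ref{finite}.

The reason for finiteness is as follows. In period coordinates $(x,y)$, the past of a Teichm\"uller geodesic is recorded by $y$ and its future by $x$. If there were many exceptional surfaces, then for a random one of them $x$ and $y$ would be almost independent. Changing the direction replaces $x$ by $x+sy$, which would be almost independent of $y$ too. So the set of badly approximable $x$ would absorb repeated sums of copies of $y$. It is too disconnected to do so.

Several ideas are borrowed. Changing the future while keeping the past is the basic move of \cite{EM}, related to the shearing in \cite{L,BQ} and developed further in \cite{BEFR}. The independence of past and future is in the spirit of Ledrappier and Young \cite{LY}. The use of repeated sums, one scale at a time, follows Hochman \cite{H}. Lemma \ref{separation} is a Margulis function argument, as in \cite{BQ}. From Teichm\"uller dynamics we need, beyond the basic theory, only Masur's criterion and the hyperbolicity of the flow on compact sets.

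Section 4 contains the application to fractals. Section 5 shows that exceptional surfaces exist, and the last section raises a question which our method does not answer.

\section{Basic definitions, notations and formulation of main theorem}

\subsection{Translation surfaces}

Fix a closed oriented surface $\Sigma$, a nonempty finite set $Z\subset\Sigma$, and cone angles at the points of $Z$. The angle $2\pi$ is allowed. Let $\T$ be the space of translation structures with these data up to isotopy, and let $\T_1$ be its area one locus. The mapping class group $\Gamma$ acts properly discontinuously on $\T$, and $\HH=\T_1/\Gamma$ is the \emph{stratum}.

Let $V=H^1(\Sigma,Z;\R)$, and let $\omega$ be the intersection form on $V$, which may be degenerate. A surface $M\in\T$ has horizontal and vertical periods $x(M),y(M)\in V$, and its area is $\omega(x(M),y(M))$. The period map $\T\to V\times V$ is a $\Gamma$-equivariant local homeomorphism. The action of $SL_2(\R)$ commutes with $\Gamma$. We use its subgroups
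\[
g_t(x,y)=(e^tx,e^{-t}y),\qquad u_s(x,y)=(x+sy,y),
\]
which satisfy $g_tu_s=u_{e^{2t}s}g_t$.

\subsection{Badly approximable directions}

For $S\in\HH$ let $\BA(S)$ be the set of $s\in\R$ such that
\[
\inf_c\ \max\{1,|y(c)|\}\,|x(c)+sy(c)|>0,
\]
where $(x(c),y(c))$ runs over the holonomy vectors of the saddle connections $c$ of $S$. For the square torus this is the set of badly approximable numbers.

The condition says that the shortest saddle connection of $g_tu_sS$ has length bounded below for $t\ge0$. By the standard compactness criterion, this means that $\{g_tu_sS:t\geq0\}$ is relatively compact in $\HH$.

Given a compact set $Q\subset\T_1$, call $M\in\T_1$, or its image in $\HH$, \emph{$Q$-bounded} if $g_tM\in\Gamma Q$ for all $t\ge0$. This is a closed condition. Thus $s\in\BA(S)$ if and only if $u_sS$ is $Q$-bounded for some $Q$.

\subsection{Absolutely friendly measures}

On the line, the definition used in \cite{F}, which goes back to \cite{KLW}, reads as follows.

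\begin{defn}
A compactly supported Borel probability measure $\tau$ on $\R$ is \textbf{absolutely friendly} if there are $C,a,\rho_1>0$ such that for all $s\in\supp\tau$, $s'\in\R$ and $0<\epsilon\le\rho\le\rho_1$,
\begin{itemize}
\item[(i)] $\tau(B(s,\rho)\cap B(s',\epsilon))\le C(\epsilon/\rho)^a\,\tau(B(s,\rho))$,
\item[(ii)] $\tau(B(s,\rho))\le C\,\tau(B(s,\rho/2))$.
\end{itemize}
\end{defn}

\begin{defn}
Let $0<\beta<1$. A nonempty closed set $K\subset\R$ is \textbf{$\beta$-perfect} if for all $s\in K$ and $0<\rho\le1$ there is $s'\in K$ with $\beta\rho\le|s-s'|\le\rho$.
\end{defn}

By (i), the support of an absolutely friendly measure has this property for some $\beta$ and all $\rho\le\rho_1$.

\subsection{Main theorem}

\begin{theorem}\label{main}
Let $\tau$ be an absolutely friendly measure on $\R$. Then in every stratum $\HH$ we have $\tau(\BA(S))=0$ for all but countably many $S\in\HH$.
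\end{theorem}

We deduce it from the following uniform statement.

\begin{theorem}\label{finite}
For every compact $Q\subset\T_1$ and every $0<\beta<1$ there is an integer $k(Q,\beta)$ with the following property. If $K$ is $\beta$-perfect, then there are at most $k(Q,\beta)$ surfaces $S\in\HH$ such that $u_sS$ is $Q$-bounded for all $s\in K$.
\end{theorem}

\section{Specific notations}

Let $r=\dim V$, and give $V$ the maximum norm $|\cdot|$ of an integral basis. Put $\|(v,w)\|=\max\{|v|,|w|\}$. Fix a compact set $Q\subset\T_1$, and let $Q^+$ be the compact set of its $Q$-bounded points. Unnamed constants $C$ and $O(\cdot)$ may depend on $Q$ and on the fixed parameters of a statement, but not on times or scales.

\medskip\noindent\textbf{Charts.} By compactness there is $\rho_0>0$ such that each $M\in Q$ has a triangulation by saddle connections which survives every change $(v,w)$ of the periods with $\|(v,w)\|\le\rho_0$. Write $M+(v,w)$ for the deformed surface. It is the endpoint of the lift to $\T$ of a straight segment of periods, and it depends continuously on $M,v,w$. All these surfaces lie in a compact set $Q'\subset\T$, and
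\begin{equation}\label{proper}
\{\gamma\in\Gamma:\gamma Q'\cap Q'\neq\emptyset\}\ \text{ is finite}.
\end{equation}
Let $g\in SL_2(\R)$, $M\in Q$ and $N=\gamma gM\in Q$. If $(v,w)$ and $\gamma g(v,w)$ both have norm at most $\rho_0$, then uniqueness of lifts gives
\begin{equation}\label{lift}
\gamma g\big(M+(v,w)\big)=N+\gamma g(v,w).
\end{equation}
For $0<\epsilon\le\rho_0$ we can partition $Q$ into finitely many Borel sets, called \emph{$\epsilon$-pieces}, such that any two points $M,M'$ of one piece satisfy $M'=M+(v,w)$ with $\|(v,w)\|\le\epsilon$.

\medskip\noindent\textbf{Hyperbolicity.} Suppose that $t\geq0$, that $M\in Q$ and $N=\gamma g_tM\in Q$, and that $g_uM\in\Gamma Q$ for $0\le u\le t$. There is $0<\kappa\le1$, depending only on $Q$, such that
\[
|e^{-t}\gamma w|\le Ce^{-\kappa t}|w|\quad\text{whenever}\quad\omega(x(M),w)=0.
\]
See \cite[Section 4]{AG}, and \cite{Fo} for absolute cohomology. We apply this to the segment, and also to the reversed segment rotated by $\pi/2$. Since $y(N)=e^{-t}\gamma y(M)$ and $x(M)=e^{-t}\gamma^{-1}x(N)$, we get for all $v\in V$
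\begin{equation}\label{hyp}
\begin{aligned}
e^{-t}\gamma v&=\omega(x(M),v)\,y(N)+O(e^{-\kappa t}|v|),\\
e^{-t}\gamma^{-1}v&=\omega(v,y(N))\,x(M)+O(e^{-\kappa t}|v|).
\end{aligned}
\end{equation}
In particular $\|\gamma^{\pm1}\|\le Ce^t$.

\medskip\noindent\textbf{Entropy.} We write $H$ for Shannon entropy and $I$ for mutual information. For a random vector or number $z$, let $z_{[\ell]}$ be the cube containing $z$ in the standard grid of mesh $e^{-\ell}$. If each value of $Y$ confines $z$ to $O(1)$ sets of diameter $O(e^{-\ell})$, then $H(z_{[\ell]}\mid Y)=O(1)$. We use this without comment.

\section{Proof of theorem}

We first state two lemmas and derive both theorems from them. The lemmas are proved in subsections \ref{sec:sep} and \ref{sec:ent}.

\subsection{Proof of Theorems \ref{main} and \ref{finite} assuming two lemmas}

\subsubsection{Statement of main lemmas}

For $M,M'\in\Gamma Q$, let $\Delta(M,M')$ be the least value of $\|(v,w)\|\le\rho_0$ such that $\gamma'M'=\gamma M+(v,w)$ for some $\gamma,\gamma'\in\Gamma$ with $\gamma M\in Q$. If there is no such $(v,w)$, put $\Delta(M,M')=\rho_0$. This number depends only on the images of $M$ and $M'$ in $\HH$. Along convergent sequences it tends to $0$ exactly when the two limits in $\HH$ agree.

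The first lemma says that distinct surfaces stay apart on average.

\begin{lemma}\label{separation}
Let $\tau$ be absolutely friendly. There are $\theta,C>0$, depending only on $Q$ and the constants of $\tau$, such that for all distinct $S,S'\in\HH$,
\[
\limsup_{t\to\infty}\int_E\Delta(g_tu_sS,g_tu_sS')^{-\theta}\,d\tau(s)\le C.
\]
Here $E$ is the set of $s\in\supp\tau$ for which both $u_sS$ and $u_sS'$ are $Q$-bounded.
\end{lemma}

The second says that a translation which is almost independent of the point being translated, and also of the result, has almost no entropy.

\begin{lemma}\label{entropy}
There is an integer $A=A(Q)\ge1$ such that for all $L\ge1$ and $\eta>0$ there is $C$ for which the following holds for all large $\ell$. Let $M\in Q^+$, $d\in V$, $\varphi\in V^*$ and $Y$ be random variables with finitely many values, and put $x=x(M)$. Suppose that $|d|,|\varphi|\le L$, that $\varphi(x)=1$, and that each value of $Y$ confines $d$ and $\varphi$ to sets of diameter at most $Le^{-A\ell}$. Then
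\[
H(d_{[\ell]})\le\eta\ell+C\Big(I\big(Y;x_{[A\ell]}\big)+I\big(Y;(x+d)_{[A\ell]}\big)+1\Big).
\]
\end{lemma}

\subsubsection{Proof of Theorem \ref{finite}}

Suppose that for every $k$ there are a $\beta$-perfect set $K$ and distinct surfaces $S_1,\dots,S_k$, all depending on $k$, such that $u_sS_i$ is $Q$-bounded for all $s\in K$. Lift the $S_i$ to $\T_1$. Put $b=\beta/4=e^{-2T}$. Decreasing $\beta$, we may assume $\kappa T\ge1$.

\medskip\noindent\underline{A tree of directions.}
For finite binary words $\mathsf w$ choose $s_{\mathsf w}\in K$ such that $s_{\mathsf w0}=s_{\mathsf w}$ and $\beta b^n\le|s_{\mathsf w1}-s_{\mathsf w}|\le b^n$, where $n$ is the length of $\mathsf w$. For $\xi=(\xi_0,\xi_1,\dots)$ let $\sigma(\xi)\in K$ be the limit of these points along $\xi$. If $\xi$ and $\xi'$ first differ at place $n$, then
\begin{equation}\label{tree}
\tfrac13\beta b^n\le|\sigma(\xi)-\sigma(\xi')|\le3b^n.
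\end{equation}
Give $\xi$ the uniform Bernoulli measure. By (\ref{tree}) the law of $\sigma(\xi)$ is Ahlfors regular, hence absolutely friendly, with constants depending only on $\beta$.

Choose $\gamma_i(\xi,n)\in\Gamma$, measurably in $\xi$, so that
\[
M(n)=\gamma_i(\xi,n)\,g_{nT}\,u_{\sigma(\xi)}S_i\in Q^+ .
\]
Let $x(n),y(n)$ be the periods of $M(n)$. Put $\lambda=|y|$, $\hat y=y/|y|$ and $\hat x=x/|x|$. Let $W(n,\ell)$ be the integer matrix by which $\gamma_i(\xi,n+\ell)\gamma_i(\xi,n)^{-1}$ acts on $V$. By (\ref{hyp}),
\begin{equation}\label{determines}
W(n,\ell)\text{ determines }\hat x(n)\text{ and }\hat y(n+\ell)\text{ up to sign and }O(e^{-\ell}).
\end{equation}

\emph{All entropies below are computed with $k,\xi,n$ fixed and $i$ uniform in $\{1,\dots,k\}$.} For a bounded function $F(k,\xi,n)$ put
\[
\Av F=\lim_k\,\lim_{n_1}\frac1{n_1}\sum_{n<n_1}\int F(k,\xi,n)\,d\xi,
\]
with both limits taken along a free ultrafilter. This is a positive linear functional, invariant under $n\mapsto n+1$. We omit the argument $n$ when no confusion can arise.

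A star will denote the quantity obtained by changing the digit $\xi_n$. The change preserves the Bernoulli measure, so $\Av F^*=\Av F$. By (\ref{tree}) and proper discontinuity,
\begin{equation}\label{sibling}
x^*=\gamma^*(x+sy),\qquad y^*=\gamma^*y,
\end{equation}
where $s$ does not depend on $i$, $\beta/3\le|s|\le3$, and $\gamma^*$ lies in a fixed finite set.

\medskip\noindent\underline{Step 1: the surfaces have positive entropy.}
If two indices give the same $\rho_0$-piece and the same $x_{[\ell]},y_{[\ell]}$, then the two surfaces have $\Delta\le e^{-\ell}$. By Lemma \ref{separation}, the probability of this event for two independent indices has average at most $Ce^{-\theta\ell}$. Entropy is at least minus the logarithm of the collision probability, so by convexity
\begin{equation}\label{positive}
\Av H(x_{[\ell]},y_{[\ell]})\ge\theta\ell-C.
\end{equation}
We shall show that the left side is $o(\ell)$ as $\ell\to\infty$.

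\medskip\noindent\underline{Step 2: past and future are almost independent.}
The numbers $a(\ell)=\Av H(W(n,\ell))$ are finite and subadditive. Put $h=\lim a(\ell)/\ell$. We claim that, with $C$ independent of $\ell$ and $p$,
\begin{equation}\label{LY}
\begin{aligned}
\Av H\big(W(n,\ell)\mid y(n)_{[p]}\big)&\ge h\ell-C,\\
\Av H\big(W(n,\ell)\mid x(n+\ell)_{[p]}\big)&\ge h\ell-C.
\end{aligned}
\end{equation}
Indeed $y(n+\ell)=e^{-\ell T}W(n,\ell)y(n)$, and the operator $e^{-\ell T}W(n,\ell)$ has bounded norm. So $y(n)_{[p]}$ and $W(n,\ell)$ leave $O(1)$ choices for $y(n+\ell)_{[p]}$. The chain rule gives
\[
H(W(n,J\ell))\le H(y(n)_{[p]})+\sum_{j=0}^{J-1}\Big(H\big(W(n+j\ell,\ell)\mid y(n+j\ell)_{[p]}\big)+C\Big).
\]
Average, divide by $J$ and let $J\to\infty$. This proves the first inequality. The second is the same argument run backwards.

It follows that, uniformly in $p$,
\begin{equation}\label{indep}
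\Av I\big(y(n)_{[p]};\,W(n,\ell),W(n+\ell,\ell)\big)\le2a(\ell)-2h\ell+C=o(\ell).
\end{equation}

\medskip\noindent\underline{Step 3: the direction of $y$ almost determines its length.}
The surface $g_{\log\lambda}M$ has periods $(\lambda x,\hat y)$. It lies in $Q_2^+$, where $Q_2=\bigcup_{|t|\le t_0}g_tQ$ for a suitable $t_0$. Let $A=A(Q_2)$, and put
\[
Y=y_{[A\ell]},\qquad\hat Y=\hat y_{[A\ell]},\qquad W=W(n,A\ell).
\]
Conditionally on $\hat Y$, we apply Lemma \ref{entropy} to $g_{\log\lambda}M$, with $d=s\lambda^2\hat y$ and $\varphi=\omega(\cdot,\hat y)$.

We have $\lambda x=\hat x/\omega(\hat x,\hat y)$, and the denominator is bounded away from $0$. By (\ref{determines}), $W$ and $\hat Y$ determine $\lambda x$ up to $O(e^{-A\ell})$. Also $H(\hat Y\mid Y)=O(1)$. Hence
\[
I\big(Y;(\lambda x)_{[A\ell]}\mid\hat Y\big)\le I(Y;W\mid\hat Y)+C\le I(Y;W)+C.
\]
Next, $\lambda x+d=\lambda(x+sy)$ is the multiple of $(\gamma^*)^{-1}\hat x^*$ on which $\varphi$ equals $1$. The same reasoning and (\ref{sibling}) give
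\[
I\big(Y;(\lambda x+d)_{[A\ell]}\mid\hat Y\big)\le I(Y^*;W^*)+C.
\]
Both right sides have average $o(\ell)$ by (\ref{indep}). Since $|d|=|s|\lambda^2$ and $\eta$ is arbitrary, the lemma yields
\begin{equation}\label{centre}
\Av H\big(\lambda_{[\ell]}\mid\hat y_{[A\ell]}\big)=o(\ell).
\end{equation}

\medskip\noindent\underline{Step 4: the future almost determines $x$.}
Put $n'=n+A\ell$, $W_1=W(n,A\ell)$ and $W_2=W(n',A\ell)$. By (\ref{determines}), these matrices determine $\hat y(n')$ and $\hat x(n')$ up to sign and $O(e^{-A\ell})$. We have $x=\hat x/(\lambda\,\omega(\hat x,\hat y))$ at time $n'$. Moreover $x(n)=e^{-A\ell T}W_1^{-1}x(n')$, where the operator has bounded norm. So (\ref{centre}), used at time $n'$, gives
\begin{equation}\label{future}
\Av H\big(x(n)_{[\ell]}\mid W_1,W_2\big)=o(\ell).
\end{equation}
Together with (\ref{indep}) this shows that $\Av I(y_{[p]};x_{[\ell]})=o(\ell)$, uniformly in $p$. By (\ref{sibling}), also $\Av I(y_{[p]};(x+sy)_{[\ell]})=o(\ell)$.

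\medskip\noindent\underline{Step 5: conclusion.}
Apply Lemma \ref{entropy} to $M\in Q_2^+$, with $d=sy$, $\varphi=\omega(\cdot,y)$ and $Y=y_{[A\ell]}$. By Step 4 we obtain
\begin{equation}\label{noy}
\Av H(y_{[\ell]})=o(\ell).
\end{equation}

Let $p=2T\ell+C$ with $C$ large. Suppose that two indices give, at time $n+\ell$, the same $\rho_0$-piece and the same $x_{[p]},y_{[p]}$. Flowing back to time $n$ and using (\ref{lift}) and (\ref{proper}), we see that their matrices $W(n,\ell)$ differ by a factor from a fixed finite set. Hence
\[
H\big(W(n,\ell)\mid x(n+\ell)_{[p]}\big)\le H\big(y(n+\ell)_{[p]}\big)+C.
\]
By (\ref{LY}) and (\ref{noy}), $h=0$. Now (\ref{future}) gives $\Av H(x_{[\ell]})\le2a(A\ell)+o(\ell)=o(\ell)$. This and (\ref{noy}) contradict (\ref{positive}). \qed

\subsubsection{Proof of Theorem \ref{main}}

Suppose that $\tau(\BA(S))>0$ for uncountably many $S$. Then there are a compact $Q$ and $\eta>0$ such that
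\[
E_S=\{s\in\supp\tau:u_sS\text{ is $Q$-bounded}\}
\]
has measure at least $\eta$ for infinitely many $S$. Let $\beta$ be the constant of perfectness of $\supp\tau$ at small scales, and let $k>k(Q,\beta)$. A sum of sufficiently many of the indicators of these sets has integral greater than $k$. So there are distinct $S_1,\dots,S_k$ such that $E=\bigcap_iE_{S_i}$ has positive measure.

By Lemma \ref{separation} and Fatou's lemma, for almost every $s\in E$ there are times $t_j\to\infty$ along which the numbers $\Delta(g_{t_j}u_sS_i,g_{t_j}u_sS_{i'})$, $i\ne i'$, stay bounded below. Fix such an $s$ which is also a $\tau$-density point of $E$. Along a subsequence, the surfaces $g_{t_j}u_sS_i$ converge to distinct points $N_i\in\HH$, and the sets $e^{2t_j}(\supp\tau-s)$ converge locally to a $\beta$-perfect set $K$.

By density and the doubling condition (ii), every $\sigma\in K$ is a limit of points $e^{2t_j}(s_j-s)$ with $s_j\in E$. Then $u_\sigma N_i=\lim g_{t_j}u_{s_j}S_i$ is $Q$-bounded. This contradicts Theorem \ref{finite}. \qed

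\subsection{Proof of Lemma \ref{separation}}\label{sec:sep}

Let $M\in Q$ have periods $(x,y)$, and suppose that $M+(v,w)$ has area one. Consider the quadratic polynomial
\[
q(\sigma)=(v+\sigma w)\wedge(x+\sigma y),
\]
with values in $\bigwedge^2V$. If $q=0$, then $(v,w)$ is a multiple of $(x,y)$. So the linear map sending $(v,w)$ to the pair $\big(q,\ \omega(v,y)+\omega(x,w)\big)$ is injective. By the area condition its second component equals $-\omega(v,w)$, which is of second order. Hence for small $(v,w)$, some coefficient of $q$ has size at least $\|(v,w)\|/C$. Consequently,
\begin{equation}\label{good}
\begin{gathered}
\{\sigma\in[-1,1]:|q(\sigma)|<\epsilon\|(v,w)\|\}\\
\text{lies in two intervals of length }C\sqrt\epsilon.
\end{gathered}
\end{equation}

Put $\theta=\min\{1,a\kappa/16\}$ and $F_t(s)=\Delta(g_tu_sS,g_tu_sS')^{-\theta}$. Let $T$ be large, with $e^{2T}$ an integer. In this proof only the constants written $C_T$ depend on $T$. Let $\mathcal I_n$ be the set of grid intervals of length $e^{-2nT}$ which meet $E$. Put
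\[
F(I)=\sup_{I\cap E}F_{nT}\quad(I\in\mathcal I_n),\qquad\Phi_n=\sum_{I\in\mathcal I_n}F(I)\,\tau(3I).
\]
Each $\Phi_n$ is finite, since $E$ is compact and $S\ne S'$.

Fix $I\in\mathcal I_n$ with $n$ large, and fix $s_0\in I\cap E$. Let $M\in Q$ represent $g_{nT}u_{s_0}S$. At most $C$ vectors $(v,w)$ of norm at most $\rho_0$ are such that $M+(v,w)$ represents $g_{nT}u_{s_0}S'$. Each of them satisfies $\|(v,w)\|^{-\theta}\le F(I)$.

Let $s=s_0+\sigma e^{-2nT}\in I\cap E$, and suppose that $F_{(n+1)T}(s)>C_T$. By (\ref{lift}), the displacement defining $F_{(n+1)T}(s)$ equals $\gamma g_Tu_\sigma(v,w)$ for one of these vectors, and that vector is small. By (\ref{hyp}) the norm of this displacement is at least
\[
C^{-1}\max\big\{e^{-2T}\|(v,w)\|,\ e^{\kappa T}|q(\sigma)|\big\}.
\]
The second bound comes from the second line of (\ref{hyp}). It shows that $v+\sigma w$ differs from a multiple of $x+\sigma y$ by $O(e^{-\kappa T}|e^T\gamma(v+\sigma w)|)$.

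Apply (\ref{good}) with $\epsilon=e^{-\kappa T/2}$. A subinterval $I'\in\mathcal I_{n+1}$ of $I$ which avoids the resulting exceptional intervals has $F(I')\le Ce^{-\theta\kappa T/2}F(I)+C_T$. The other subintervals have $F(I')\le Ce^{2\theta T}F(I)+C_T$. By (i) and (ii), their weights $\tau(3I')$ add up to at most $Ce^{-a\kappa T/4}\tau(3I)$. Therefore
\[
\Phi_{n+1}\le C\big(e^{-\theta\kappa T/2}+e^{2\theta T-a\kappa T/4}\big)\Phi_n+C_T\le\tfrac12\Phi_n+C_T
\]
once $T$ is large enough. So $\limsup\Phi_n\le2C_T$. Finally, (\ref{lift}) gives $F_t\le C_TF_{nT}$ on $E$ for $nT\le t\le(n+1)T$. \qed

\subsection{Proof of Lemma \ref{entropy}}\label{sec:ent}

\subsubsection{Preliminaries}

For $\varphi\in V^*$ with $|\varphi|\le L$, put
\[
\Lambda(Q,\varphi)=\{x(M):M\in Q^+,\ \varphi(x(M))=1\}.
\]
We show that this set is uniformly disconnected, in norms adapted to the flow.

Choose $0<\epsilon_0\le\rho_0$ so small that, in (\ref{hyp}), $|w|\le\epsilon_0$ implies $|e^{-t}\gamma w|\le\rho_0$. Let $\Lambda$ be the part of $\Lambda(Q,\varphi)$ which comes from a single $\epsilon_0$-piece. For $x\in\Lambda$ fix $M\in Q^+$ in that piece with $x(M)=x$. For $t\ge0$ fix $\gamma_t$ with $\gamma_tg_tM\in Q$, and define a norm on $V$ by
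\[
|v|_{x,t}=|e^t\gamma_tv|+e^{\kappa t}|\varphi(v)|.
\]

\begin{pro}\label{norms}
There are $C_0\ge1$ and $0<\epsilon\le\rho_0/2$, depending only on $Q$ and $L$, such that the following hold for all $x\in\Lambda$, $v\in V$ and $t,u\ge0$.
\begin{itemize}
\item[(a)] $C_0^{-1}|v|\le|v|_{x,0}\le C_0|v|$, and $C_0^{-1}e^{\kappa u}|v|_{x,t}\le|v|_{x,t+u}\le C_0e^{2u}|v|_{x,t}$.
\item[(b)] If $x'\in\Lambda$ and $|x'-x|_{x,t}\le\rho_0$, then $|\cdot|_{x,t}$ and $|\cdot|_{x',t}$ agree up to the factor $C_0$.
\item[(c)] If $x=x_0,x_1,\dots,x_p\in\Lambda$ and $|x_j-x_{j-1}|_{x,t}\le\epsilon$ for all $j$, then $|x_p-x|_{x,t}<\rho_0/2$.
\end{itemize}
\end{pro}

\begin{proof}
(a) Only the lower bound for $|v|_{x,t+u}$ needs proof. Put $t'=t+u$, $v_t=e^t\gamma_tv$ and $c=\omega(v,y(M))$. The second line of (\ref{hyp}) gives
\[
v=cx+O(e^{-\kappa t'}|v_{t'}|),\qquad|v_t|\le C|c|+Ce^{-\kappa u}|v_{t'}|.
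\]
Applying $\varphi$ to the first relation gives $|c|\le Ce^{-\kappa t'}|v|_{x,t'}$. The second then gives $|v|_{x,t}\le Ce^{-\kappa u}|v|_{x,t'}$.

(b) The surface chosen for $x'$ is $M'=M+(x'-x,w)$ with $|w|\le\epsilon_0$. By (\ref{lift}), $\gamma_tg_tM'\in Q'$. Now use (\ref{proper}).

(c) Suppose there are counterexamples with $\epsilon\to0$. Cut each chain at its first point at distance at least $\rho_0/2$ from $x$. Put $N=\gamma_tg_tM$ and $v_j=e^t\gamma_t(x_j-x)$, so that $|v_j|=|x_j-x|_{x,t}\le\rho_0$. As in (b), there are $w_j$ with $|w_j|\le\rho_0$ such that $N+(v_j,w_j)$ is $Q$-bounded. The functional $\psi=\varphi\circ(e^t\gamma_t)^{-1}$ has bounded norm, and $\psi(x(N))=1$, $\psi(v_j)=0$.

Passing to a limit, we obtain $N\in Q^+$, a functional $\psi$ with $\psi(x(N))=1$, and a connected compact set $\mathcal C\subset\ker\psi$ which contains $0$ and another point. For every $v\in\mathcal C$ there is $w$ with $\|(v,w)\|\le\rho_0$ such that $N+(v,w)$ is $Q$-bounded. These surfaces share a triangulation, and none of them has a vertical saddle connection. In particular the sign of the horizontal period of each edge is constant on $\mathcal C$.

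Fix a triangle, and follow the vertical ray which enters it from the vertex with the middle horizontal coordinate. This ray never meets a vertex. The edge through which it leaves each later triangle is decided by the sign of an integer combination of horizontal periods, and this combination is nonzero. So each initial part of the sequence of crossed edges is a locally constant function of $v\in\mathcal C$. As $\mathcal C$ is connected, the whole sequence is constant.

By Masur's criterion \cite{M}, the vertical flow of a surface whose forward geodesic does not diverge is uniquely ergodic. So the ray crosses the edges with frequencies proportional to their widths. Hence $x(N)+v$ is a multiple of $x(N)$ for every $v\in\mathcal C$. Applying $\psi$ gives $v=0$, a contradiction.
\end{proof}

\begin{pro}\label{cube}
There is $C_1\ge1/\rho_0$, depending only on $Q$ and $L$, with the following property. Let $x\in\Lambda$, $t\ge0$, $0<\zeta\le1/2$ and $p\ge C_1\log(1/\zeta)$. Let $z,v_1,\dots,v_p\in V$ satisfy
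\[
|v_j|_{x,t}\ge\zeta,\qquad|z-x|_{x,t}+\sum_j|v_j|_{x,t}\le1/C_1.
\]
Then for some $P\subset\{1,\dots,p\}$, the point $z+\sum_{j\in P}v_j$ has $|\cdot|_{x,t}$-distance at least $\zeta^{C_1}$ from $\Lambda$.
\end{pro}

\begin{proof}
Suppose that each of these points is within $\zeta^{C_1}$ of $\Lambda$. We take $C_1$ large, and the constants $C$ below do not depend on it. Choose $x'\in\Lambda$ within $\zeta^{C_1}$ of $z$. By (b) we may use $|\cdot|_{x',t}$ in place of $|\cdot|_{x,t}$ at the cost of a factor $C_0$.

By (a), for each $j$ there is an integer $0\le u\le C\log(1/\zeta)$ such that
\[
\frac{\epsilon}{4C_0e^2}\le|v_j|_{x',t+u}\le\frac\epsilon4.
\]
Some value of $u$ serves at least $C_1/C$ indices. Every norm on $V$ is within a factor $r$ of the maximum norm in some basis. Sorting these vectors by their largest coordinate and its sign, we find some of them whose sum has $|\cdot|_{x',t+u}$-norm at least $\rho_0$.

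Add these vectors to $z$ one at a time, and replace each resulting point by a nearby point of $\Lambda$, beginning with $x'$. In the norm $|\cdot|_{x',t+u}$ each replacement moves a point by at most $C_0^2e^{2u}\zeta^{C_1}\le\epsilon/4$. The chain so obtained contradicts (c).
\end{proof}

\subsubsection{Sums of independent vectors}

\begin{pro}\label{sums}
Let $A_0=\lceil7/\kappa\rceil$. For all $L\geq1$ and $\eta>0$ there are $m$ and $c>0$ such that the following holds for all large $\ell$. Let $D_1,\dots,D_m$ be independent random vectors in $V$ of norm at most $L$. Suppose that each gives probability at most $e^{-\eta\ell}$ to every set of diameter at most $e^{-\ell}$. Then for all $z_0\in V$ and $|\varphi|\le L$,
\[
\PP\Big(\dist\big(z_0+D_1+\dots+D_m,\ \Lambda(Q,\varphi)\big)\le e^{-A_0\ell}\Big)\le e^{-c\ell}.
\]
\end{pro}

\begin{proof}
It suffices to treat one of the finitely many parts $\Lambda$. Let $R\ge1$ and $m$ be constants to be chosen below, and put
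\[
\delta=\frac{e^{-2R}}{4mC_0C_1},\qquad\zeta=\frac{\delta e^{-2R}}{2C_0},\qquad p=\Big\lceil C_1\log\frac1\zeta\Big\rceil,\qquad n_1=\Big\lceil\frac{2\ell}{\kappa R}\Big\rceil.
\]
Thus $p=O(R+\log m)$, and $n_1R\le3\ell/\kappa$ for large $\ell$. By (a), an error of size $2e^{-A_0\ell}$ tends to zero with $\ell$ in all the norms $|\cdot|_{x,t}$ with $t\le n_1R$. For $\mathbf d=(d_1,\dots,d_m)$ write $z(\mathbf d)=z_0+\sum d_j$.

\medskip\noindent\underline{A tree of boxes.}
A \emph{box} is a product $\B=\B_1\times\dots\times\B_m$ of positive probability. Call it \emph{alive} if $z(\mathbf d)$ is within $2e^{-A_0\ell}$ of a point of $\Lambda$ for some $\mathbf d\in\B$. In that case fix such a point $x_\B$. We construct boxes of levels $0,\dots,n_1$ so that the factors of an alive box $\B$ of level $n$ have $|\cdot|_{x_\B,nR}$-diameter at most $\delta$.

At level $0$ use a fixed fine grid. Let $\B$ be alive of level $n<n_1$. For $\mathbf d\in\B$ and any alive box $\B'\subset\B$,
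\begin{equation}\label{near}
|z(\mathbf d)-x_\B|_{x_\B,nR}\le2m\delta,\qquad|x_{\B'}-x_\B|_{x_\B,nR}\le2m\delta.
\end{equation}
By (a) and (b), the norms of $x_\B$ and $x_{\B'}$ agree up to the factor $C_0$, both at time $nR$ and at time $(n+1)R$.

Choose a basis in which $|\cdot|_{x_\B,(n+1)R}$ is within a factor $r$ of the maximum norm. Cut each $\B_j$ by a cubical grid in that basis, with cells of $|\cdot|_{x_\B,(n+1)R}$-diameter $\delta/C_0$. The resulting boxes are the children of $\B$, and they have the required property. There is $C_2$, independent of $R$ and $m$, such that a set of diameter at most $\delta$ in this norm meets at most $C_2$ cells, and $\B_j$ meets at most $J=C_2e^{2rR}$ cells.

If the event in the proposition occurs, then $\mathbf D=(D_j)$ lies in an alive box of level $n_1$. By (a), the factors of such a box have diameter at most $e^{-\ell}$, so
\begin{equation}\label{small}
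\PP(\mathbf D\in\B)\le e^{-m\eta\ell}.
\end{equation}

Let $\B$ be alive of level $n$, and let $\mathbf D,\mathbf D'$ be independent copies conditioned on $\B$. Call the index $j$ \emph{active} if
\[
\PP\big(|D_j-D_j'|_{x_\B,nR}\ge\zeta\big)\ge1/J.
\]
Call $\B$ \emph{spread} if at least $p$ indices are active. Let $\eta'>0$ be one more constant to be chosen.

\medskip\noindent\underline{Boxes with at most $\eta'n_1$ spread ancestors.}
Let $\pi_1,\pi_2,\dots$ be the conditional probabilities of the cells into which $\B_j$ is cut. Always $\sum\sqrt{\pi_i}\le\sqrt J$. If $j$ is not active, all but $1/J$ of the conditional mass lies in a $|\cdot|_{x_\B,nR}$-ball of radius $\zeta$. This ball meets at most $C_2$ cells, so by Cauchy--Schwarz
\[
\sum\sqrt{\pi_i}\le C_3:=\sqrt{C_2}+1.
\]
Hence the sum of $\PP(\B'\mid\B)^{1/2}$ over the children $\B'$ is at most $C_3^mJ^{p/2}$ if $\B$ is not spread, and at most $J^{m/2}$ in any case.

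There are at most $2^{n_1}$ possibilities for the set of spread levels. Using (\ref{small}), the alive boxes of level $n_1$ with at most $\eta'n_1$ spread ancestors have total probability at most
\[
Ce^{-m\eta\ell/2}\,(2C_3)^{mn_1}\,J^{(p+m\eta')n_1/2}.
\]
We have $J^{n_1}\le e^{C_4\ell}$, with $C_4$ independent of $R$ and $m$. First choose $R$ so that $(2C_3)^{3/(\kappa R)}\le e^{\eta/8}$. Then put $\eta'=\eta/(4C_4)$, and choose $m$ so large that $p\le m\eta'$. The total probability is then at most $Ce^{-m\eta\ell/8}$.

\medskip\noindent\underline{Boxes with more than $\eta'n_1$ spread ancestors.}
Let $\B$ be spread of level $n$, and fix $p$ active indices. With probability at least $J^{-p}$, the copies $\mathbf D$ and $\mathbf D'$ differ by at least $\zeta$ at each of these indices. Replacing some of these coordinates of $\mathbf D$ by those of $\mathbf D'$ gives $2^p$ tuples, each with the same law as $\mathbf D$. By Proposition \ref{cube} and (\ref{near}), it follows that with conditional probability at least $c_0=(2J)^{-p}$, the point $z(\mathbf D)$ has $|\cdot|_{x_\B,nR}$-distance at least $\zeta^{C_1}$ from $\Lambda$.

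Choose $n_0$ with $2m\delta C_0^2e^{-\kappa Rn_0}<\zeta^{C_1}$. By (\ref{near}) and (a), such a $\mathbf D$ lies in no alive box of level $n+n_0$. So a spread box is followed by an alive box $n_0$ levels later with conditional probability at most $1-c_0$.

Of more than $\eta'n_1$ spread levels, at least $\eta'n_1/n_0-1$ lie in a single residue class modulo $n_0$ and do not exceed $n_1-n_0$. So the alive boxes now under consideration have total probability at most $n_0(1-c_0)^{\eta'n_1/n_0-1}$. This too is exponentially small in $\ell$.
\end{proof}

\subsubsection{Proof of Lemma \ref{entropy}}

Let $Q_1=\bigcup_{|t|\le1}g_tQ$. Let $A_0$ be the constant of Proposition \ref{sums} for $Q_1$, and put $A=A_0+1$. Denote by $I_0$ the sum of the two mutual informations in the lemma. Since $H(d_{[\ell]})\le r\ell+O(1)$, it suffices to assume $H(d_{[\ell]})>\eta\ell$ and to prove that $I_0\ge c'\ell-O(1)$ for some $c'>0$.

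For each value of $Y$ fix compatible values $d(Y)$ and $\varphi(Y)$. Call a value of $Y$ \emph{light} if the cube $d(Y)_{[\ell]}$ has probability at most $e^{-\eta\ell/2}$ for the law of $d(Y)$. At most $e^{\eta\ell/2}$ cubes fail this test, so
\[
\eta\ell\le\tfrac12\eta\ell+r\ell\,\PP(Y\text{ is light})+O(1).
\]
Thus $Y$ is light with probability at least $p_0=\eta/(3r)$. Conditioned on this event, $\pm d(Y)$ satisfies the hypothesis of Proposition \ref{sums} with $\eta/3$ in place of $\eta$. Let $m$ and $c$ be the resulting constants, and fix an even integer $n\ge2m/p_0$.

Form a Markov chain of copies $(x_j,d_j,\varphi_j,Y_j)$, $1\le j\le n+1$, as follows. For odd $j$, sample copy $j+1$ conditionally on having the same value of $(x+d)_{[A\ell]}$ as copy $j$. For even $j$, do the same with $x_{[A\ell]}$. Let $X$ be the centre of the cube $(x_1)_{[A\ell]}$. Then
\[
x_{n+1}=X+\sum_{j=1}^n(-1)^{j-1}d(Y_j)+O(e^{-A\ell}),
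\]
and $\varphi(Y_{n+1})(x_{n+1})=1+O(e^{-A\ell})$. Flowing the last surface for time $O(e^{-A\ell})$ makes the latter value exactly $1$. So for large $\ell$ we always have
\begin{equation}\label{event}
\dist\Big(X+\sum_{j=1}^n(-1)^{j-1}d(Y_j),\ \Lambda\big(Q_1,\varphi(Y_{n+1})\big)\Big)\le e^{-A_0\ell}.
\end{equation}

Let $\mathcal E$ be the event that (\ref{event}) holds and at least $m$ of $Y_1,\dots,Y_n$ are light. Under the joint law $\nu$ of $(X,Y_1,\dots,Y_{n+1})$ it has probability at least $p_0/2$. Under the product $\nu'$ of the marginals it has probability at most $2^ne^{-c\ell}$. To see this, choose the $m$ light indices, fix all the other variables, and apply Proposition \ref{sums}. The relative entropy therefore satisfies
\[
D(\nu\,\|\,\nu')\ge\nu(\mathcal E)\log\frac1{\nu'(\mathcal E)}-\log2\ge\tfrac12p_0c\ell-O(1).
\]
On the other hand, by the Markov property and the data processing inequality,
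\[
D(\nu\,\|\,\nu')=\sum_{j=1}^{n+1}I(Y_j;X,Y_1,\dots,Y_{j-1})\le(n+1)I_0 .
\]
This proves the lemma. \qed

\section{Application to fractals}

Let $\phi_1,\dots,\phi_m$ be contracting similarities of $\R^d$ with attractor $\mathcal K$. A \textbf{self-similar measure} on $\mathcal K$ is the probability measure satisfying $\mu=\sum p_i(\phi_i)_*\mu$ for given weights $p_i>0$. We impose no separation condition and no condition on the rotations. Call $\mu$ and $\mathcal K$ \textbf{spanning} if $\mathcal K$ lies in no affine hyperplane. For $d=1$ every non-atomic $\mu$ is spanning.

A $C^1$ map $F$ from a neighbourhood of $\mathcal K$ to $\T_1$ defines the one-form
\[
\alpha_z(\cdot)=\omega\big(x(F(z)),\ D_z(x\circ F)(\cdot)\big).
\]
It measures the speed of the family in the horocycle direction.

\begin{theorem}\label{fractal}
Let $\mu$ be a spanning self-similar measure on $\R^d$, and let $F$ be as above. Then for $\mu$-almost every $z$ with $\alpha_z\ne0$, the trajectory $\{g_tF(z):t\ge0\}$ is unbounded in $\HH$.
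\end{theorem}

For a word $\mathsf v$ let $\phi_{\mathsf v}$ be the corresponding composition, with ratio $\rho_{\mathsf v}$ and orthogonal part $O_{\mathsf v}$.

\begin{lemma}\label{nocopy}
Let $\mathcal K$ be spanning, let $f\neq0$ be a linear functional on $\R^d$, and let $N\in\HH$. Then there is no compact $Q$ such that $u_{f(z)}N$ is $Q$-bounded for all $z\in\mathcal K$.
\end{lemma}

\begin{proof}
Suppose there is such a $Q$. There is $\epsilon>0$ such that $u_sM\notin\Gamma M$ for $M\in Q$ and $0<|s|\le\epsilon$. Otherwise $u_{s_j}M_j=\gamma M_j$ with $s_j\to0$ and $\gamma$ fixed. Then $\gamma$ fixes a limit point of the $M_j$, so it has finite order, and some $u_s$ with $s\neq0$ fixes $M_j$ in $\T$. This is impossible, since $u_s$ changes the periods.

Translating coordinates, assume that $0\in\mathcal K$. Restricting to a piece $\phi_{\mathsf v}(\mathcal K)$, and changing $f$ and $N$ accordingly, assume that $|f|\operatorname{diam}\mathcal K\le\epsilon$, where $|f|$ is the Euclidean norm. For $|f'|=|f|$ put
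\[
\mathcal S(f')=\{M\in\HH:u_{f'(z)}M\text{ is $Q$-bounded for all }z\in\mathcal K\}.
\]
The pairs $(M,f')$ with $M\in\mathcal S(f')$ form a compact set. Since $\mathcal K$ is spanning, the diameter of $f'(\phi_{\mathsf v}\mathcal K)$ is comparable to $\rho_{\mathsf v}$. So the sets $f'(\mathcal K)$ are $\beta$-perfect with one $\beta$. By Theorem \ref{finite}, each $\mathcal S(f')$ has at most $k=k(Q,\beta)$ elements.

If $e^{-2t}=\rho_{\mathsf v}$, then the map
\[
\Psi_{\mathsf v}:M\mapsto g_t\,u_{f'(\phi_{\mathsf v}(0))}M
\]
sends $\mathcal S(f')$ into $\mathcal S(f'\circ O_{\mathsf v})$. The inverse of an orthogonal matrix is a limit of its positive powers. By compactness, $\mathcal S(f\circ O_{\mathsf v}^{-n})\ne\emptyset$ for all $n$.

Choose $k^2+1$ words $\mathsf v_j$ for which the sets $f(\phi_{\mathsf v_j}\mathcal K)$ are pairwise disjoint. Appending to each word all the others, we may assume that they have the same ratio. Let $z_j$ be the fixed point of $\phi_{\mathsf v_j}$. The numbers $f(z_j)$ are distinct.

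Let $n\to\infty$ along a sequence on which every $O_{\mathsf v_j}^n$ tends to the identity. Choose $M_{j,n}\in\mathcal S(f\circ O_{\mathsf v_j}^{-n})$. The points $\Psi_{\mathsf v_j^n}(M_{j,n})$ all lie in $\mathcal S(f)$, so $k+1$ of them coincide. Pass to a subsequence on which these $k+1$ indices are fixed and $M_{j,n}\to M_j\in\mathcal S(f)$. Cancelling the common factor $g_t$ and taking the limit, we find that the $k+1$ points $u_{f(z_j)}M_j$ coincide. By the choice of $\epsilon$ the corresponding $M_j$ are distinct. So $\mathcal S(f)$ has more than $k$ elements, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fractal}]
Suppose the theorem fails. Then there is a compact $Q\supset F(\mathcal K)$ such that the closed set $E=\{z\in\mathcal K:F(z)\in Q^+\}$ has positive measure in $\{\alpha\ne0\}$.

By L\'evy's zero--one law on the coding space, there is $z\in E$ with $\alpha_z\ne0$, with a coding whose initial words $\mathsf w_n$ give $E$ conditional probability tending to $1$. So for each word $\mathsf v$, the set $\phi_{\mathsf w_n}\phi_{\mathsf v}(\mathcal K)$ meets $E$ for all large $n$. Hence every $p\in\mathcal K$ is a limit of points $p_n\in\mathcal K$ with $\phi_{\mathsf w_n}(p_n)\in E$.

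Write $z=\phi_{\mathsf w_n}(q_n)$ with $q_n\in\mathcal K$. Fix a small $c>0$, define $t_n$ by $\rho_{\mathsf w_n}=ce^{-2t_n}$, and choose $N_n=\gamma_ng_{t_n}F(z)\in Q$. Along a subsequence, $N_n\to N$, $q_n\to q$ and $O_{\mathsf w_n}\to O$. Put $f=c\,\alpha_z\circ O\ne0$.

We have $F(\phi_{\mathsf w_n}(p_n))=F(z)+(v_n,w_n)$, where
\[
e^{2t_n}v_n\to c\,D_z(x\circ F)\big(O(p-q)\big),\qquad w_n\to0.
\]
By the first line of (\ref{hyp}), $\gamma_ng_{t_n}(v_n,w_n)\to\big(f(p-q)\,y(N),\,0\big)$. For small $c$ we may apply (\ref{lift}), and we get
\[
\gamma_ng_{t_n}F(\phi_{\mathsf w_n}(p_n))\to u_{f(p-q)}N.
\]
So $u_{f(p)}(u_{-f(q)}N)$ is $Q$-bounded for all $p\in\mathcal K$. This contradicts Lemma \ref{nocopy}.
\end{proof}

\begin{cor}\label{directions}
Let $\mu$ be a non-atomic self-similar measure on $\R$. Then $\mu(\BA(S))=0$ for every translation surface $S$. The same holds for the image of $\mu$ under any $C^1$ diffeomorphism, and also when directions are measured by angle.
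\end{cor}

\begin{proof}
Let $\psi$ be the diffeomorphism. Take $F(z)=u_{\psi(z)}S$, or the rotation of $S$ by the angle $\psi(z)$. Then $\alpha=\pm\psi'(z)\,dz$.
\end{proof}

An interval exchange is of \emph{bounded type} if the distances between the singularities of its $n$th iterate are bounded below by a constant times $1/n$.

\begin{cor}
Fix an irreducible permutation on $d+1$ letters, and identify the open simplex of length vectors with an open subset of $\R^d$. If $\mu$ is a spanning self-similar measure supported in it, then $\mu$-almost no interval exchange is of bounded type.
\end{cor}

\begin{proof}
Suspend the exchange with lengths $\lambda$ using a fixed suspension datum, and rescale vertically to area one. This gives a smooth family $F$ with $x(F(\lambda))=\lambda$. We have $\omega(\lambda,\lambda)=0$ and $\omega(\lambda,y(F(\lambda)))=1$. So $\omega(\lambda,\cdot)$ does not vanish on the tangent space of the simplex, and $\alpha\neq0$ everywhere. By Vorobets' identity \cite[Proposition 1.1]{HMU}, an exchange is of bounded type exactly when the forward trajectory of its suspension is bounded.
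\end{proof}

This applies, for instance, to exchanges of three intervals whose lengths lie on a Cantor dust, a Koch curve or a Sierpi\'nski gasket.

\section{Exceptional surfaces}

The exceptional set in Theorem \ref{main} can be infinite. Let $\tau$ be the measure of \cite[Section 6]{F}, which is supported on badly approximable numbers, and let $S$ be the square torus. Then $\tau(\BA(u_sS))=1$ for every rational $s$, and these surfaces form an infinite set.

Exceptions occur in higher genus too. Let $S$ be any surface of genus at least two without marked points. By \cite{CCM}, its badly approximable directions are winning for the absolute game. In that game Black chooses nested intervals, and after each choice White deletes a subinterval of relative length at most $\beta$. For small $\beta$, Black always has two replies of relative length $\beta$ at relative distance at least $\beta$. Following both replies at every move against White's winning strategy, we obtain a Cantor set in $\BA(S)$. Its uniform measure is Ahlfors regular, hence absolutely friendly. So each such surface is exceptional for some $\tau$.

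\section{Distribution of trajectories}

Our results concern boundedness in the stratum. They do not say where the unbounded trajectories go. For Lebesgue measure, Chaika and Eskin \cite{CE} proved equidistribution on every surface, and for the torus Simmons and Weiss \cite{SW} proved it for self-similar measures. We have not been able to answer the following.

\begin{question}
Let $\mu$ be a non-atomic self-similar measure on $\R$ and let $S$ be a translation surface. Is $\{g_tu_sS:t\ge0\}$ equidistributed in the $SL_2(\R)$-orbit closure of $S$ for $\mu$-almost every $s$?
\end{question}

\end{document}
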